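\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Hn}{\mathbb H^n}
\newcommand{\bB}{\mathbb B}
\newcommand{\bS}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\sP}{\mathscr P}
\newcommand{\sK}{\mathscr K}
\newcommand{\sN}{\mathscr N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Uniqueness for the fractional CR Yamabe equation]{Uniqueness for the fractional CR Yamabe equation in Heisenberg groups of large dimension}
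\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R03, 35R11, 35B53, 53C18}

\begin{abstract}
We prove that there is an absolute constant $n_0$ such that, for all $n\ge n_0$ and all $0<s<1$, the only positive finite energy solutions of the fractional CR Yamabe equation in the Heisenberg group $\Hn$ are the extremals of Frank and Lieb. No symmetry, minimality or Morse index assumption is made. The proof rests on a new divergence identity of Jerison--Lee type for the conformal extension problem, which we write in complex hyperbolic space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

Let $\Hn$ be the Heisenberg group, with coordinates $g=(z,\sigma)$, horizontal Laplacian $\mathscr L$, homogeneous dimension $Q=2n+2$ and gauge $|g|=(|z|^4+16\sigma^2)^{1/4}$. For $0<s<1$ the conformal fractional operator $\mathscr L_s$ of \cite{BFM} was identified in \cite{FGMT}, up to a constant, with the Dirichlet-to-Neumann map of
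\begin{equation}\label{ext}
\mathfrak L_{(s)}=\p_{yy}+\frac{1-2s}{y}\p_y+\frac{y^2}{4}\p_{\sigma\sigma}+\mathscr L .
\end{equation}
This is one of the \emph{hybrid} operators whose heat kernels were constructed by Garofalo and Tralli in \cite{GT}. Much of the interest in it comes from the fractional CR Yamabe equation
\begin{equation}\label{yam}
\mathscr L_s u=u^{\frac{Q+2s}{Q-2s}}.
\end{equation}
It is known, see \cite{CH,RT} and the heat equation proofs in \cite{GTfeel,GTinter}, that $\mathscr L_s$ has a fundamental solution of the form $C_{(s)}|g|^{2s-Q}$, and that \eqref{yam} is solved by
\begin{equation}\label{bubble}
u_y(z,\sigma)=\left(\frac{\Gamma(\frac{Q+2s}4)}{\Gamma(\frac{Q-2s}4)}\right)^{\frac{Q-2s}{2s}}
\left(\frac{16y^2}{(|z|^2+y^2)^2+16\sigma^2}\right)^{\frac{Q-2s}4},\qquad y>0.
\end{equation}
The question whether these functions and their left translates are the only positive solutions is stated as open by Garofalo, Loiudice and Vassilev in \cite{GLV}, for $\Hn$ and for the other groups of Heisenberg type. The purpose of this paper is to answer it in $\Hn$ for all but finitely many $n$.

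By a \emph{finite energy solution} of \eqref{yam} we mean a nonnegative $u\in L^{\frac{2Q}{Q-2s}}(\Hn)$ such that
\begin{equation}\label{inteq}
u(g)=C_{(s)}\int_{\Hn}|(g')^{-1}\circ g|^{2s-Q}\,u(g')^{\frac{Q+2s}{Q-2s}}\,dg'.
\end{equation}
Every nonnegative weak solution in the energy space of $\mathscr L_s$ is of this kind. Our main result is the following.

\begin{theorem}\label{T:main}
There is an absolute constant $n_0$ such that, for every $n\ge n_0$ and every $0<s<1$, each finite energy solution $u\not\equiv0$ of \eqref{yam} is a left translate of one of the functions \eqref{bubble}.
\end{theorem}

Thus, for $n\ge n_0$ and $Q-2<\lambda<Q$, every positive critical point of the Hardy--Littlewood--Sobolev quotient with kernel $|g|^{-\lambda}$ is a maximiser. We stress that $n_0$ does not depend on $s$. The proof is effective, but we have not computed $n_0$, and the value it gives is very large. The dimensions $n<n_0$, the orders $s>1$ and the other groups of Heisenberg type are not covered.

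To place Theorem \ref{T:main} in context, we recall that its Euclidean counterpart was proved by Chen, Li and Ou \cite{CLO} and by Y.~Y.~Li \cite{Li} with moving planes and spheres. In $\Hn$ the local case $s=1$ is the theorem of Jerison and Lee \cite{JL}, obtained from a divergence identity in the spirit of Obata \cite{Ob}; see \cite{JLi} for the removal of the energy assumption in that case. For $s\ne1$ Frank and Lieb \cite{FL} proved that \eqref{bubble} are the only \emph{minimisers} of the Sobolev quotient, up to translations and multiples, and Wang and Yang \cite{WY} found the sharp constant for $0<s<1$ in all groups of Heisenberg type. Such variational results do not exclude solutions of higher energy. The sharp decay of arbitrary solutions is proved in \cite{GLV}, and the local rigidity of \eqref{bubble} is studied in \cite{LRSZ}. A classification for \eqref{inteq} by moving planes is asserted in \cite{PV}. However, the kernel comparison on which that method usually rests is not available in $\Hn$, where no nontrivial isometry of the gauge distance fixes a hypersurface. We have not verified the argument of \cite{PV}, and we make no use of it.

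We next describe the proof. The extension of $u$ associated with \eqref{ext} is, up to a power of $y$, an eigenfunction $F$ of the Laplacian of complex hyperbolic space, see \cite{FGMT,RT}. For the functions \eqref{bubble} one has $F=f(\vf)$, with an explicit profile $f$ and a K\"ahler potential $\vf$. For a general solution we \emph{define} $\vf$ by $F=f(\vf)$, and we regard \eqref{yam} as an overdetermined condition at infinity. We then construct a vector field whose flux at infinity vanishes because of \eqref{yam}, and whose divergence is a quadratic form in the tensors that measure how far $\vf$ is from the model. After adding three correctors of Hardy type, this form becomes positive in large dimension.

Several ideas are borrowed. The vector field is modelled on that of \cite{JL}, see also \cite{MO}. It is suggested by reading \eqref{ext} as a horizontal Laplacian with $2(1-s)$ additional variables, as in \cite{MOZ,GT}. Comparison with a one-dimensional profile goes back to Kr\"oger \cite{Kr}, and integral identities for overdetermined and nonlinear boundary problems to Weinberger \cite{We} and Escobar \cite{Es}.

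The paper is organised as follows. Section \ref{S:ball} transfers the problem to the unit ball and collects the properties of $F$. In Section \ref{S:JL} we prove the divergence identity, Proposition \ref{P:id}. These two sections hold for every $n\ge1$. Section \ref{S:pos} establishes the positivity, Proposition \ref{P:pos}, and ends with the proof of Theorem \ref{T:main}.

\section{The extension problem in the complex hyperbolic ball}\label{S:ball}

In this section we introduce the function $\vf$ and determine its behaviour at infinity. Throughout the paper
\[
N=n+1,\qquad \alpha=\frac{N-s}2,\qquad \beta=\frac{N+s}2,
\]
so that the exponent in \eqref{yam} is $\beta/\alpha$. We denote by $\bB$ the unit ball of $\mathbb C^N$, by $\bS$ its boundary, and by $\mu$ the normalised surface measure on $\bS$. We write $\zeta\cdot\eta=\sum\zeta_j\eta_j$ and
\[
\sP(\zeta,\eta)=\frac{1-|\zeta|^2}{|1-\zeta\cdot\bar\eta|^2},\qquad \zeta\in\bB,\ \eta\in\bS .
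\]

\subsection{The equation on the sphere}
By \cite[Section 1.4]{Ru},
\begin{equation}\label{hyp}
\int_\bS|1-\zeta\cdot\bar\eta|^{-2\alpha}d\mu(\eta)={}_2F_1(\alpha,\alpha;N;|\zeta|^2),\qquad |\zeta|\le1 .
\end{equation}
Let $c_0<\infty$ be the value of \eqref{hyp} at $|\zeta|=1$, and let
\[
\sK w(\xi)=c_0^{-1}\int_\bS|1-\xi\cdot\bar\eta|^{-2\alpha}w(\eta)\,d\mu(\eta).
\]
We use the following standard consequences of conformal covariance, see \cite{BFM,FL}. If $\mathscr C$ is the Cayley transform, then $u\mapsto v=(u/u_1)\circ\mathscr C^{-1}$ maps the finite energy solutions of \eqref{yam} onto the nonnegative solutions $v\in L^{N/\alpha}(\bS)$ of
\begin{equation}\label{sph}
v=\sK(v^{\beta/\alpha}).
\end{equation}
It maps the translates of \eqref{bubble} onto the functions $\sP(\zeta,\cdot)^\alpha$, $\zeta\in\bB$. If $\Phi$ is an automorphism of $\bB$ and $v$ solves \eqref{sph}, then so does $v_\Phi=\big(v/\sP(\Phi(0),\cdot)^\alpha\big)\circ\Phi$.

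From now on we fix a nonnegative solution $v\not\equiv 0$ of \eqref{sph} in $L^{N/\alpha}(\bS)$.

\begin{lemma}\label{L:reg}
The function $v$ is positive and smooth.
\end{lemma}

\begin{proof}
Put $v_L=v^{s/\alpha}\mathbf 1_{\{v>L\}}$, and let $N/\alpha\le r<\infty$. As $L\to\infty$ we have $v_L\to0$ in $L^{N/s}$. By the Hardy--Littlewood--Sobolev inequality of \cite{FS}, for large $L$ the map $w\mapsto\sK(v_Lw)$ is therefore a contraction of both $L^{N/\alpha}$ and $L^r$. Since $v-\sK(v_Lv)$ is bounded, we get $v\in L^r$. Taking $r$ large in \eqref{sph} shows that $v$ is bounded. It is also bounded away from zero, because the kernel is.

On spherical harmonics of bidegree $(j,k)$ the operator $\sK$ has eigenvalue $\frac{(\alpha)_j(\alpha)_k}{(\beta)_j(\beta)_k}$, see \cite[Section 5]{FL}, and this is $O((1+j+k)^{-s})$. Hence $\sK$ maps the Sobolev space $H^r(\bS)$ into $H^{r+s}(\bS)$. Since $H^r\cap L^\infty$ is stable under composition with smooth functions, iteration gives $v\in C^\infty$.
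\end{proof}

\subsection{Two Poisson integrals}
We give $\bB$ the K\"ahler metric with potential $\vf_0=-\log(1-|\zeta|^2)$. Its Christoffel symbols are $\Gamma_{ij}^k=\delta_{ik}\p_j\vf_0+\delta_{jk}\p_i\vf_0$. Unless otherwise stated, tensors are written in a unitary frame and repeated indices are summed. We write $\p\psi=(\nabla_i\psi)$ and $\Box=\nabla_{\bar i}\nabla_i$. For $(1,0)$-forms we set
\[
\ip XY=\Re X_i\overline{Y_i},\qquad \dv Y=\Re\nabla_{\bar i}Y_i .
\]
Up to a constant factor, $\dv Y$ is the Riemannian divergence of the real part of $Y$. For any function $\psi$ one has
\begin{equation}\label{ricci}
\nabla_{\bar k}\nabla_i\nabla_j\psi=\nabla_i\nabla_{\bar k}\nabla_j\psi-\delta_{ik}\nabla_j\psi-\delta_{jk}\nabla_i\psi .
\end{equation}
For $\eta\in\bS$ the form $\ell=-\p\log\sP(\cdot,\eta)$ satisfies
\begin{equation}\label{ell}
|\ell|=1,\qquad \nabla_i\ell_j=-\ell_i\ell_j,\qquad \nabla_{\bar i}\ell_j=\delta_{ij}.
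\end{equation}
By homogeneity it is enough to check \eqref{ricci} and \eqref{ell} at the origin, where they are immediate.

Since $\sP(\zeta,\cdot)^\alpha$ solves \eqref{sph} and $\sK$ is symmetric, the following two integrals coincide:
\begin{equation}\label{F}
F(\zeta)\overset{def}{=}\int_\bS\sP(\zeta,\cdot)^\alpha\, v^{\beta/\alpha}\,d\mu=\int_\bS\sP(\zeta,\cdot)^\beta\, v\,d\mu .
\end{equation}
The function $F$ is positive and tends to zero at $\bS$. By \eqref{ell} it solves
\begin{equation}\label{eig}
\Box F+\alpha\beta F=0 .
\end{equation}

\begin{lemma}\label{L:F}
We have $F\le1$, and if $F(\zeta)=1$ then $v=\sP(\zeta,\cdot)^\alpha$. Moreover,
\begin{equation}\label{grad}
\beta-\frac{|\p F|}{F}\ \ge\ \max\Big\{s,\ \frac\beta2F^{\frac1{N-1}}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $v$ by $v_\Phi$ replaces $F$ by $F\circ\Phi$, so we may work at $\zeta=0$. There $F=\int v\,d\mu=\int v^{\beta/\alpha}d\mu\ge F^{\beta/\alpha}$. Hence $F\le1$, with equality only if $v\equiv1$.

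The first integral in \eqref{F} gives $|\p F|\le\alpha F$, which is the bound by $s$ in \eqref{grad}. Consider next the probability measure $d\varpi=v\,d\mu/F$, and write its barycentre as $r\xi$ with $r\ge0$ and $\xi\in\bS$. The second integral in \eqref{F} gives $|\p F|=\beta rF$. From $\int v^{s/\alpha}d\varpi=1$ we get $\int\log v\,d\varpi\le0$. Newton's theorem in $\mathbb R^{2N}$ and Jensen's inequality now give
\[
1=\int_\bS|\xi-\eta|^{2-2N}d\mu=F\int_\bS \frac{|\xi-\eta|^{2-2N}}{v}\,d\varpi\ge F\Big(\int_\bS|\xi-\eta|^2d\varpi\Big)^{1-N}=F\,(2-2r)^{1-N}.
\]
This is the remaining bound.
\end{proof}

\subsection{The potential $\vf$}
By \eqref{hyp}, the solution $v\equiv1$ has $F=f(\vf_0)$, where
\[
f(\vf)=\ve^{\alpha}\,{}_2F_1(\alpha,\alpha;N;1-\ve),\qquad \ve=e^{-\vf},\quad \vf\ge0 .
\]
We have $f\ge\ve^\alpha$ and
\begin{equation}\label{ode}
(1-\ve)f''+Nf'+\alpha\beta f=0,\qquad f'=-\frac{\alpha\beta}N\,\ve^\alpha\,{}_2F_1(\alpha+1,\alpha;N+1;1-\ve).
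\end{equation}
In particular $f$ decreases from $1$ to $0$. In view of Lemma \ref{L:F}, Theorem \ref{T:main} will follow once we show that
\begin{equation}\label{contra}
F<1\quad\text{in }\bB
\end{equation}
is impossible for large $N$. \emph{We assume \eqref{contra} from now on.} We define a smooth function $\vf>0$ on $\bB$ by $F=f(\vf)$. Functions of $\vf$, such as $\ve$, are regarded as functions on $\bB$, and a prime always means $d/d\vf$.

Near $\bS$ we use the coordinates $x=1-|\zeta|^2$ and $\eta=\zeta/|\zeta|$. We write $O_*(x)$ for a function which is $O(x)$ and remains so after any number of differentiations by $x\p_x$ and by the generators of $U(N)$. These generators span the tangent spaces of $\bS$.

\begin{lemma}\label{L:bdry}
We have $\vf=\vf_0-\frac1\alpha\log v(\eta)+O_*(x)$.
\end{lemma}

\begin{proof}
For smooth $w$ let $I_w(r,\eta)=\int_\bS|1-r\eta\cdot\bar\xi|^{-2\alpha}(w(\xi)-w(\eta))\,d\mu(\xi)$. The kernel is invariant under the unitary map which fixes $\eta$ and equals $-I$ on $\eta^\perp$. After symmetrising under this map, $w(\xi)-w(\eta)$ is replaced by a function which is $O(|1-\eta\cdot\bar\xi|)$, and hence $O(|1-r\eta\cdot\bar\xi|)$. With $x=1-r^2$, it follows from \eqref{hyp} that $\p_r^jI_w=O(x^{1-j})$ for $j\ge1$. The map $w\mapsto I_w$ commutes with $U(N)$, and therefore $I_w=c_0(\sK w-w)+O_*(x)$.

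Gauss' connection formula gives ${}_2F_1(\alpha,\alpha;N;1-x)=c_0+c_1x^s+O_*(x)$ for some constant $c_1$. Taking $w=v^{\beta/\alpha}$ and using \eqref{sph}, we obtain
\[
F=x^\alpha\big(c_0v+c_1x^sv^{\beta/\alpha}+O_*(x)\big).
\]
Put $\tilde\vf=-\log(xv^{1/\alpha})$. Since $1+s/\alpha=\beta/\alpha$, the function $f(\tilde\vf)$ has the same expansion. Hence $\log f(\vf)=\log f(\tilde\vf)+O_*(x)$. All derivatives of the inverse function of $\log f$ are bounded near $-\infty$, and the lemma follows.
\end{proof}

\section{A Jerison--Lee identity for the extension operator}\label{S:JL}

In this section we construct the vector field described in the introduction. Set
\[
\kappa=-\frac{f''}{f'},\qquad \varrho=e^{\vf}(f')^2,\qquad\text{so that}\quad \varrho'=(1-2\kappa)\varrho .
\]
With $p=\p\vf$ and $t=|p|^2$ we define
\[
D_{ij}=\nabla_ip_j+p_ip_j,\qquad E_{i\bar j}=\nabla_{\bar j}p_i-\delta_{ij},\qquad W=1-\ve-t .
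\]
The tensor $D$ is symmetric, $E$ is Hermitian, and $D,E,W$ all vanish when $\vf=\vf_0$. We write $(D\bar X)_i=D_{ij}\overline{X_j}$ and $(EX)_i=E_{i\bar j}X_j$. By \eqref{ode}, equation \eqref{eig} becomes
\begin{equation}\label{trace}
\tau\overset{def}{=}\operatorname{tr}E=-\kappa W .
\end{equation}
We fix $\eta_0\in\bS$, and let $V=1/\sP(\cdot,\eta_0)$ and $\ell=\p\log V$. Finally, we set
\begin{gather*}
q=\ell-p,\qquad \omega=1-\bar\ell\cdot p-\tfrac12W,\qquad \Lambda=\omega q,\\
P=D\bar p+Ep,\qquad U=D\bar p-Ep,\\
a=D\bar q+\tfrac12U,\qquad b_0=Eq+\tfrac12Wq,\qquad b=b_0-\tfrac12U .
\end{gather*}
From the definitions and $|\ell|=1$ we get
\begin{equation}\label{alg}
\begin{gathered}
\omega=\ve+\tfrac12W-\bar q\cdot p,\qquad h\overset{def}{=}\Re\omega=\tfrac12(\ve+|q|^2),\\
L\overset{def}{=}\ip\Lambda p=(\ve+\tfrac12W)h-|\omega|^2 .
\end{gathered}
\end{equation}

\subsection{The identity}
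We first record the derivatives of these quantities.

\begin{lemma}\label{L:der}
One has
\begin{gather}
\p W=-P-Wp,\qquad \p(V\omega)=V(\Lambda-a),\qquad \p(V\bar\omega)=-Vb,\label{d1}\\
\begin{aligned}
\nabla_i(V\Lambda_j)&=-V(a_iq_j+\omega D_{ij}+p_i\Lambda_j+p_j\Lambda_i),\\
\nabla_{\bar i}(V\Lambda_j)&=-V(\overline{b_i}\,q_j+\omega E_{j\bar i}),
\end{aligned}\label{d2}\\
\nabla_{\bar i}D_{ij}=\nabla_j\tau+\tau p_j+(Ep)_j,\qquad \nabla_{\bar i}E_{i\bar j}=\nabla_{\bar j}\tau,\label{d3}\\
\dv P=2\kappa\ip Pp-\big(\kappa(1-t)+2\kappa't\big)W-\ip Up+|D|^2+|E|^2,\label{d4}\\
\dv(\mathrm i\varrho U)=0.\label{d5}
\end{gather}
\end{lemma}

\begin{proof}
We have $\p t=P+(1-t)p$ and $\p\ve=-\ve p$, which give the formula for $\p W$. By \eqref{ell},
\[
\p(\bar\ell\cdot p)=(1-\bar\ell\cdot p)p+D\bar\ell,\qquad \p(\ell\cdot\bar p)=(1-\ell\cdot\bar p)\ell+E\ell .
\]
Hence $\p\omega=-\omega p-a$ and $\p\bar\omega=-\bar\omega\ell-b$, and \eqref{d1} follows. The formulas \eqref{d2} follow from \eqref{d1} and
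\[
\nabla_iq_j=-D_{ij}-p_iq_j-p_jq_i-q_iq_j,\qquad \nabla_{\bar i}q_j=-E_{j\bar i}.
\]
By \eqref{ricci} we have $\nabla_{\bar i}\nabla_jp_i=\nabla_j\tau-(N+1)p_j$, whereas $\nabla_{\bar i}(p_ip_j)=(N+1+\tau)p_j+(Ep)_j$. Adding these gives the first formula in \eqref{d3}. The second holds because two barred derivatives commute.

From \eqref{d3} we obtain
\begin{align*}
\nabla_{\bar i}(D\bar p)_i&=\p\tau\cdot\bar p+\tau t-U\cdot\bar p+|D|^2,\\
\nabla_{\bar i}(Ep)_i&=\overline{\p\tau\cdot\bar p}+\tau+|E|^2 .
\end{align*}
By \eqref{trace} and \eqref{d1} we have $\p\tau=\kappa P+(\kappa-\kappa')Wp$. The real part of the sum of the two lines is \eqref{d4}. Since $Ep\cdot\bar p$ is real, the imaginary part of their difference is $(2\kappa-1)\Im(U\cdot\bar p)$. As $\varrho'=(1-2\kappa)\varrho$, this proves \eqref{d5}.
\end{proof}

We shall use the following seven $(1,0)$-forms, all of class $C^1$. The first four enter the identity, and the last three are the correctors of Section \ref{S:pos}:
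\begin{gather*}
Y_1=D\bar\Lambda-\tau\Lambda,\qquad Y_2=E\Lambda-\tau\Lambda,\qquad Y_3=W\Lambda,\qquad Y_4=-\mathrm i(\Im\omega)U,\\
Y_5=hW^2p,\qquad Y_6=W^2\Lambda,\qquad Y_7=-|W|WP-\tfrac{1-s}3|W|^3p .
\end{gather*}

\begin{proposition}\label{P:id}
Let the functions $A(\vf)$, $B(\vf)$ solve
\begin{equation}\label{AB}
A'=(2\kappa+1)A-2\alpha-1,\qquad B'=(2\kappa-1)B-A-2\alpha,
\end{equation}
and let $\mathscr V=\varrho V\big(AY_1+BY_2-(2\alpha+\frac12)Y_3+Y_4\big)$. Then
\begin{align}\label{id}
-\frac{\dv\mathscr V}{\varrho V}={}&h\Big(A|D|^2+B|E|^2-\frac\kappa2(B+A'+B')W^2\Big)+|a|^2+|b|^2\\
&+(A-1)\ip{D\bar q}a+(B-1)\ip{b_0}b+\frac{A'+B'}2\,W\ip qb .\notag
\end{align}
\end{proposition}

\begin{proof}
Put $T=\ip qb+h\tau$, so that $\dv(V\Lambda)=-VT$ by \eqref{d2}. From \eqref{d1}--\eqref{d3} we find
\begin{align*}
V^{-1}\dv(VY_1)&=\tau L+\ip{Ep-2D\bar p}\Lambda-\ip{D\bar q}a-h|D|^2+\tau T,\\
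V^{-1}\dv(VY_2)&=-\ip{Eq}b-h|E|^2+\tau T,\\
V^{-1}\dv(VY_3)&=-\ip P\Lambda-WL-WT .
\end{align*}
In the first two lines the derivatives of $\tau$ have cancelled. By \eqref{d1} we have $\p\Im(V\omega)=-\frac{\mathrm i}2V(\Lambda-a+b)$, and so \eqref{d5} gives
\[
(\varrho V)^{-1}\dv(\varrho VY_4)=\tfrac12\ip U{\Lambda-a+b}.
\]
The derivatives of the coefficients are $(A\varrho)'=(2A-2\alpha-1)\varrho$, $(B\varrho)'=-(A+2\alpha)\varrho$ and $\varrho'=(1-2\kappa)\varrho$. They are multiplied respectively by
\[
\ip{Y_1}p=\ip{D\bar p}\Lambda-\tau L,\qquad \ip{Y_2}p=\ip{Ep}\Lambda-\tau L,\qquad \ip{Y_3}p=WL .
\]
We collect the terms of $(\varrho V)^{-1}\dv\mathscr V$, using \eqref{trace}. The coefficients of $\ip{D\bar p}\Lambda$, $\ip{Ep}\Lambda$ and $WL$ are, in this order,
\begin{gather*}
-2A+(2A-2\alpha-1)+(2\alpha+\tfrac12)+\tfrac12=0,\\
A-(A+2\alpha)+(2\alpha+\tfrac12)-\tfrac12=0,\\
-\kappa\big(A-(2A-2\alpha-1)+(A+2\alpha)\big)+2\kappa(2\alpha+\tfrac12)=0 .
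\end{gather*}
The coefficient of $WT$ is $-\kappa(A+B)+2\alpha+\frac12=-\frac12(B+A'+B')$. We are left with
\begin{align*}
-\frac{\dv\mathscr V}{\varrho V}={}&A\big(h|D|^2+\ip{D\bar q}a\big)+B\big(h|E|^2+\ip{Eq}b\big)\\
&+\tfrac12(B+A'+B')WT+\tfrac12\ip U{a-b}.
\end{align*}
Since $\frac12U=a-D\bar q=b_0-b$, this is \eqref{id}.
\end{proof}

\subsection{The flux at infinity}
Lemma \ref{L:bdry} shows that none of the seven forms produces a boundary term.

\begin{lemma}\label{L:flux}
If $Z(\vf)$ is smooth and bounded, then for $1\le l\le7$
\[
\lim_{x\to0^+}\int_{\{1-|\zeta|^2>x\}}\dv(Z\varrho VY_l)\,d\mathrm{vol}=0 .
\]
\end{lemma}

\begin{proof}
The constants in this proof may depend on $v$, $N$ and $s$. Given a point near $\bS$, we rotate the coordinates so that it is $(0,\dots,0,r)$ with $r>0$. A unitary frame at this point consists of $x^{1/2}\p_j$ for $j<N$, and $x\p_N$. The normal component of $Y$ is a constant multiple of $\Re Y_N$. The sphere $\{1-|\zeta|^2=x\}$ has area $O(x^{-N})$, and $\varrho=O(x^{2\alpha-1})$ by \eqref{ode} and Lemma \ref{L:bdry}. It thus suffices to prove that
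\begin{equation}\label{normal}
V(Y_l)_N=O(x^2),
\end{equation}
for then the flux is $O(x^{2\alpha+1-N})=O(x^{1-s})$.

Let $\psi=\vf-\vf_0$. In Euclidean coordinates $D_{ij}=\p_i\p_j\psi+\p_i\psi\,\p_j\psi$ and $E_{i\bar j}=\p_i\p_{\bar j}\psi$. By Lemma \ref{L:bdry} the Euclidean gradient of $\psi$ is bounded, and its Euclidean Hessian is $\psi_{xx}\,dx\otimes dx+O(1)$ with $\psi_{xx}=O(1/x)$. In the unitary frame we thus have, for $j<N$,
\begin{gather*}
p_j=O(x^{1/2}),\qquad p_N=1+O(x),\qquad \ve,\,W,\,\tau=O(x),\\
D_{Nj},\,E_{N\bar j}=O(x^{3/2}),\qquad D_{NN}=O(x),\qquad D_{NN}-E_{N\bar N}=O(x^2).
\end{gather*}
It follows that $P_N=O(x)$ and $U_N=O(x^2)$.

Next let $d=|1-\zeta\cdot\bar\eta_0|\le2$, so that $V=d^2/x$ and $q=\p\log(1-\zeta\cdot\bar\eta_0)-\p\psi$. Then $q_j=O(x^{1/2}/d)$ and $q_N=O(x/d)$, and \eqref{alg} gives $\omega=O(x/d)$. Hence
\[
V=O(1/x),\qquad V\omega=O(1),\qquad V\Lambda_j=O(x^{1/2}),\qquad V\Lambda_N=O(x).
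\]
Inserting these bounds in the definitions of the $Y_l$ gives \eqref{normal}.
\end{proof}

\section{Positivity in large dimension}\label{S:pos}

The right-hand side of \eqref{id} has no evident sign, because of the term in $W^2$. In this section we correct it. We assume that $N$ exceeds a suitable absolute constant. All constants $c,C>0$, including those implied by $O(\cdot)$, are now \emph{absolute}: they do not depend on $N$, $s$, $v$ or the point.

\subsection{The profile}
We begin with estimates for functions of the single variable $\vf\ge0$. Set
\[
\gamma=\alpha-\kappa,\qquad \chi=\kappa'-\frac{\kappa\gamma}{2\alpha}.
\]

\begin{lemma}\label{L:model}
The following hold.
\begin{itemize}
\item[(i)] $\kappa\ge N/5$, \ $0<\kappa'\le\gamma\le(\frac12+\frac1N)\alpha$, \ $\ve\le C\gamma/N$, \ and $\gamma\le1+N\sqrt\ve$.
\item[(ii)] $|\chi|\le\min\{1,\gamma\}$.
\item[(iii)] If $s>\frac12$, then $\chi\ge(s-\frac12)\frac{\gamma}{25(1+\gamma)}$.
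\item[(iv)] If $s\le\frac12$, then $\chi\ge-\frac{1-2s}8-\frac1N$ and $\chi\ge-\frac1{16}-\frac12N^2\ve$.
\item[(v)] $|\kappa'(\vf+r)-\kappa'(\vf)|\le C\gamma(\vf)(r+\frac1N)$ for $r\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Euler's integral, $G={}_2F_1(\alpha+1,\alpha;N+1;\cdot)$ is increasing and log-convex on $[0,1)$. By \eqref{ode} we have $\gamma=\ve\,(G'/G)(1-\ve)$. Hence $\gamma>0$ and $e^\vf\gamma$ is nondecreasing, that is, $\kappa'\le\gamma$. We also get $\kappa(0)=\frac{\alpha\beta}{N+1}$. Differentiating the equation in \eqref{ode} twice gives
\begin{align}
(1-\ve)\kappa'&=\gamma(\gamma+s)-\ve\kappa(\kappa+1),\label{ric}\\
(1-\ve)\kappa''&=-(2\gamma+s)\kappa'+\ve(\kappa+1)(\kappa-2\kappa').\label{ric2}
\end{align}
By \eqref{ric2} we have $\kappa'(0)>0$, and at a first zero of $\kappa'$ we would have $\kappa''>0$. So $\kappa'>0$ everywhere, and $\kappa\ge\kappa(0)$. The last two bounds in (i) follow from \eqref{ric} and $0<\kappa'\le\gamma$.

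Eliminating $\ve(\kappa+1)$ between \eqref{ric} and \eqref{ric2}, we obtain
\begin{equation}\label{chi}
(1-\ve)\chi'=\Big(s-\frac12+\frac\ve2\Big)\kappa'-H\chi,\qquad H=\frac2\kappa\big(\alpha(\gamma+s)-(1-\ve)\kappa'\big).
\end{equation}
By (i) we have $2(1-\frac1\alpha)\gamma\le H\le5(1+\gamma)$. At $\vf=0$ the right-hand side of \eqref{chi} vanishes, whence $0<\chi(0)<1$. That right-hand side is negative where $\chi=1$. It is positive where $\chi=-\frac{(1-2s)_+}{8(1-1/\alpha)}$, because there $\kappa'\le\gamma/2$. So $\chi$ stays between these two values. Together with (i), this proves (ii) and the first bound in (iv). The second bound in (iv) follows from \eqref{ric}, since $\chi\ge\kappa'-\frac\gamma2\ge\gamma^2-\frac\gamma2-\frac12N^2\ve$.

If $s>\frac12$, we now know that $\chi\ge0$, so $\kappa'\ge\gamma/5$. The right-hand side of \eqref{chi} is then positive wherever $\chi$ does not exceed the lower bound in (iii). That bound is a decreasing function of $\vf$, and (iii) follows.

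Finally, $|(\kappa\gamma/2\alpha)'|\le\gamma$ and $\gamma$ decreases, so it suffices to prove (v) with $\chi$ in place of $\kappa'$. If $\ve(\vf)\le\frac12$, then \eqref{chi} and (ii) give $|\chi'|\le C\gamma$ on $[\vf,\infty)$. Otherwise $\gamma(\vf)\ge cN$ by (i), and $|\chi|\le1$ is enough.
\end{proof}

\begin{lemma}\label{L:AB}
The system \eqref{AB} has a bounded solution on $[0,\infty)$, and it satisfies
\[
A,\,B=\frac\alpha\kappa+O\Big(\frac1N\Big),\qquad \frac{A'}B,\ \frac{B'}B=-\frac{\kappa'}\kappa+O\Big(\frac\gamma{N^2}\Big).
\]
\end{lemma}

\begin{proof}
For bounded $\psi$, the unique bounded solution of $Z'=(2\kappa\pm1)Z-\psi$ is
\[
Z(\vf)=\int_0^\infty\psi(\vf+r)\exp\Big(-\int_\vf^{\vf+r}(2\kappa\pm1)\Big)dr .
\]
Since $\kappa\ge N/5$ and $0<\kappa'\le N$, the exponential kernel has mass $\frac1{2\kappa(\vf)}+O(N^{-2})$ and first moment $O(N^{-2})$. Consequently, if $|\psi(\vf)|\le\Psi$ and $|\psi(\vf+r)-\psi(\vf)|\le\Psi\,(r+\frac1N)$ for $r\ge 0$, then
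\begin{equation}\label{lap}
Z(\vf)=\frac{\psi(\vf)}{2\kappa(\vf)}+O\Big(\frac\Psi{N^2}\Big).
\end{equation}
With $\Psi=CN$ this gives the estimate for $A$, and then that for $B$. The derivatives $A'$ and $B'$ are bounded solutions of equations of the same form, with $\psi=-2\kappa'A$ and $\psi=A'-2\kappa'B$ respectively. The integral formula first shows that $A',B'=O(\gamma/N)$. By Lemma \ref{L:model}(v) we may then apply \eqref{lap} with $\Psi=C\gamma(\vf)$.
\end{proof}

From now on $A$ and $B$ are the functions of Lemma \ref{L:AB}.

\subsection{A pointwise gain}
The corrector $Y_5$ will contribute the quantity
\begin{equation}\label{M}
M\overset{def}{=}N-\kappa(W+2t)=s+2\gamma+\kappa(W+2\ve).
\end{equation}
We show that it controls all the errors. Let $\theta=s/4$ if $s>\frac12$, and $\theta=10^{-6}$ if $s\le\frac12$. Define
\[
m=(M-s)+(1-s)^2+\min\{1,\gamma\},\qquad R=\theta M-2\theta^2+\frac{1-2s}8+\chi .
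\]

\begin{lemma}\label{L:gain}
At every point of $\bB$ we have $t\le4$, $h\le5$, $W^2\le20h$, $M\ge s$, and
\begin{equation}\label{small}
\frac\gamma N+\ve+|W|+|1-t|\le C\,\frac mN,\qquad m\le N+2 .
\end{equation}
If $s>\frac12$, then $(M-s)+(1-s)^2+\chi\ge cm$ and $R\ge cm$. If $s\le\frac12$, then $R\ge\theta m/400$.
\end{lemma}

\begin{proof}
Let $\mathfrak g=-f'/f$. By \eqref{ode} we have $\alpha\beta/\mathfrak g=N-(1-\ve)\kappa$. Hence $\mathfrak g$ increases, and $\alpha\beta/N\le\mathfrak g\le\alpha$. Since $\mathfrak g'=\mathfrak g(\mathfrak g-\kappa)$, we also get $\kappa\le\mathfrak g$. By \eqref{grad} we have $\mathfrak g\sqrt t=|\p F|/F\le\alpha$, so that $t\le4$. Therefore $|q|\le3$ and $h\le5$. Moreover $|W|\le\ve+3|q|$, which gives $W^2\le20h$. Next,
\[
M=\frac{\alpha\beta}{\mathfrak g}-\kappa t\ \ge\ \frac{\alpha\beta-\mathfrak g^2t}{\mathfrak g}\ \ge\ \beta-\frac{|\p F|}F .
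\]
Since $F\ge\ve^\alpha\ge\ve^{N/2}$, \eqref{grad} yields $M\ge s$ and $M\ge\frac N4(\sqrt\ve)^{N/(N-1)}$. If $N\sqrt\ve\ge\frac1{10}$, then $(\sqrt\ve)^{1/(N-1)}\ge\frac12$. Hence in all cases
\begin{equation}\label{Neps}
N\sqrt\ve\le\max\{\tfrac1{10},8M\}.
\end{equation}
By Lemma \ref{L:model}(i) this gives $\gamma\le10+8(M-s)$, and so $\gamma\le10m$ and $\ve\le Cm/N$. The rest of \eqref{small} follows from \eqref{M}, from $1-t=W+\ve$, and from $M\le N$.

If $s>\frac12$, then $R=\frac s4(M-s)+\frac18(1-s)^2+\chi$. Both claims follow from Lemma \ref{L:model}(iii), on distinguishing $s\le\frac34$ and $s\ge\frac34$.

If $s\le\frac12$, we use Lemma \ref{L:model}(iv). When $M\ge\frac1{80}$ we have $R\ge\theta M-2\theta^2-\frac1N\ge\theta M/2$ and $m\le161M$. When $M<\frac1{80}$ we have $s<\frac1{80}$, $m\le3$, and $N^2\ve\le\frac1{100}$ by \eqref{Neps}. In this case $R\ge\frac18-\frac1{320}-\frac1{16}-\frac1{200}-2\theta^2\ge\frac1{20}$.
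\end{proof}

\subsection{The corrected identity}
The next proposition is the main estimate of the paper.

\begin{proposition}\label{P:pos}
There are absolute constants $K$, $N_0$ and $c>0$ with the following property. Let $K'=K$ if $s>\frac12$ and $K'=0$ if $s\le\frac12$, and let
\[
\mathscr X=-\mathscr V+B\varrho V\Big(\theta Y_5+\frac KNY_6+\frac{K'}NY_7\Big).
\]
If $N\ge N_0$, then $\dv\mathscr X\ge c\,B\varrho V\,W^4$ in $\bB$.
\end{proposition}

\begin{proof}
Put $\nu=B'/B$, which is $O(m/N)$ by Lemma \ref{L:AB} and \eqref{small}. We use the weighted divergence
\[
\Dv Y=\frac{\dv(B\varrho VY)}{B\varrho V}=\dv Y+\ip Y{q+(2-2\kappa+\nu)p}.
\]
Since $\dv p=N-\kappa W$, we have
\begin{equation}\label{Divp}
\Dv p=M+(2+\nu)t+\ip qp .
\end{equation}
We introduce the tensors $\tilde E=E+\frac\kappa{2\alpha}W I$ and
\[
D^*_{ij}=D_{ij}+(\tfrac14-\theta)Wp_ip_j,\qquad E^*_{i\bar j}=\tilde E_{i\bar j}-(\tfrac14+\theta)Wp_i\overline{p_j},
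\]
and the nonnegative quantities
\[
\sN_0=h\big(|D^*|^2+|E^*|^2+mW^2\big)+|a|^2+|b|^2,\qquad \sN=\sN_0+|\omega|^2W^2+W^4 .
\]
We write $X\simeq X'$ when $X-X'=O(N^{-1/2}\sN)$.

Two bounds will be used repeatedly to discard terms. We have $(\frac14-\theta)^2\le(1-s)^2\le m$ and $|q|^2\le2h$. We also have $U=2(a-D\bar q)$, $b_0=b+\frac12U$ and $P=2D\bar p-U$. Therefore
\begin{equation}\label{r1}
\sqrt h\,|D|+|D\bar q|+|U|+|b_0|+\sqrt h\,|P|\le C\sqrt{\sN_0}.
\end{equation}
Since $m\le N+2$, we have in addition
\begin{equation}\label{r2}
\frac mN\,hW^2\le\frac{\sN_0}N,\qquad \frac mN\,|q||W|\le CN^{-1/2}\sqrt{\sN_0}.
\end{equation}

\smallskip
\noindent\emph{Step 1: the identity.} Let $\mathscr Q_0=-\dv\mathscr V/(B\varrho V)$. By \eqref{trace} and $N=2\alpha+s$,
\[
|E|^2-\frac\kappa2W^2=|\tilde E|^2-\Big(\frac{\kappa\gamma}{2\alpha}+\frac{s\kappa^2}{4\alpha^2}\Big)W^2 .
\]
By Lemma \ref{L:AB} we have $A/B=1+O(1/N)$, $1/B=\kappa/\alpha+O(1/N)$, and $-\kappa\frac{A'+B'}{2B}=\kappa'+O(\gamma/N)$. We divide \eqref{id} by $B$ and use \eqref{small}, \eqref{r1}, \eqref{r2}. This gives
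\begin{equation}\label{Q0}
\mathscr Q_0\simeq h\Big(|D|^2+|\tilde E|^2+\Big(\chi-\frac s4\Big)W^2\Big)+\mathscr S,
\end{equation}
where
\[
\mathscr S=\frac\kappa\alpha\big(|a|^2+|b|^2\big)+\frac\gamma\alpha\big(\ip{D^*\bar q}a+\ip{E^*q}b\big).
\]
Here we replaced $D\bar q$ and $b_0$ by $D^*\bar q$ and $E^*q$. This is allowed by \eqref{r2}, because the differences are $O(|q||W|)$ and $\gamma/\alpha=O(m/N)$. Since $|q|^2\le2h$ and $\frac\gamma\alpha=1-\frac\kappa\alpha\le0.51$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{S}
\mathscr S\ge\tfrac15\big(|a|^2+|b|^2\big)-\tfrac12h\big(|D^*|^2+|E^*|^2\big).
\end{equation}

\smallskip
\noindent\emph{Step 2: the corrector $Y_5$.} By \eqref{d1} we have $\p h=\frac12(\Lambda-a-b)-h\ell$. With \eqref{Divp}, and then \eqref{alg} and \eqref{small}, we obtain
\begin{align*}
\Dv Y_5&=hW^2\big(M+(\nu-1)t\big)+\tfrac12W^2\big(L-\ip{a+b}p\big)-2hW\ip Pp\\
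&\simeq hW^2(M-1)-\tfrac12W^2\big(|\omega|^2+\ip{a+b}p\big)-2hW\ip Pp .
\end{align*}
Expanding the squares of $D^*$ and $E^*$, and using \eqref{small}, we find
\begin{align*}
|D|^2+|\tilde E|^2-2\theta W\ip Pp={}&|D^*|^2+|E^*|^2-\tfrac12W\ip Up\\
&+\big(\tfrac18+\theta-2\theta^2+O(m/N)\big)W^2 .
\end{align*}
Combining these two formulas with \eqref{Q0} yields
\begin{align*}
\mathscr Q_0+\theta\Dv Y_5\simeq{}&h\big(|D^*|^2+|E^*|^2+RW^2\big)+\mathscr S\\
&-\tfrac12hW\ip Up-\tfrac\theta2W^2\big(|\omega|^2+\ip{a+b}p\big).
\end{align*}
Since $|p|\le2$ and $h\le|\omega|$, we have by \eqref{r1}
\[
\tfrac12|hW\ip Up|\le C|\omega||W|\sqrt{\sN_0},\qquad \tfrac\theta2W^2|\ip{a+b}p|\le\tfrac1{10}\big(|a|^2+|b|^2\big)+5\theta^2W^4 .
\]
If $s\le\frac12$, then $m\ge\frac14$, and so $W^4\le80\,mhW^2\le80\,\sN_0$. By Lemma \ref{L:gain} and the choice of $\theta$, in this case $5\theta^2W^4\le\frac12RhW^2$. Using \eqref{S} and $R\ge cm$, we conclude that
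\begin{equation}\label{step2}
\mathscr Q_0+\theta\Dv Y_5\ge c\,\sN-C|\omega|^2W^2-C\,\mathbf 1_{\{s>1/2\}}W^4-CN^{-1/2}\sN .
\end{equation}
The other two correctors absorb the second and third terms on the right.

\smallskip
\noindent\emph{Step 3: the corrector $Y_6$.} By \eqref{d1}, \eqref{d2} and \eqref{alg},
\[
\Dv Y_6=W^2\big(2\kappa(|\omega|^2-\ve h)+(\nu-1)L-\ip qb\big)-2W\ip P\Lambda .
\]
By \eqref{small} and \eqref{r1}, every term other than $2\kappa|\omega|^2W^2$ is $O(\sN)$. Hence
\begin{equation}\label{step3}
\frac1N\Dv Y_6\ge\frac25|\omega|^2W^2-\frac CN\sN .
\end{equation}

\smallskip
\noindent\emph{Step 4: the corrector $Y_7$.} Here $s>\frac12$. Let $E^\circ$ be the trace-free part of $E$. Then $|E|^2=|E^\circ|^2+\kappa^2W^2/N$ and $|E^\circ|\le|\tilde E|\le|E^*|+C|W|$. From \eqref{d1}, \eqref{d4} and \eqref{Divp} we get
\begin{align*}
\Dv Y_7={}&|W|\Big(2|P|^2+(1-s-\nu)W\ip Pp+\Big(\Pi-\frac{1-s}3\big(M+(\nu-1)t\big)\Big)W^2\Big)\\
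&-|W|W\Big(|D|^2+|E^\circ|^2-\ip Up+\ip Pq+\frac{1-s}3W\ip qp\Big),
\end{align*}
where $\Pi=\kappa(1-t)+2\kappa't-\kappa^2W/N$. The second line is $O(\sN)$. This follows from \eqref{r1}, from $W^2\le20h$, and from the bound $|\ip qp|\le|W|+|\omega|$ given by \eqref{alg}. By \eqref{M}, \eqref{small} and $|\chi|\le1$,
\[
\Pi=\frac\kappa NM+t\Big(2\kappa'-\frac\kappa N(2\gamma+s)\Big)=\frac\kappa N(M-s)+2\chi+O\Big(\frac mN\Big).
\]
Minimising over $P$ costs $\frac t8(1-s-\nu)^2W^2$. So the first line is at least
\[
|W|^3\Big(\Big(\frac\kappa N-\frac{1-s}3\Big)(M-s)+\Big(\frac13-\frac18\Big)(1-s)^2+2\chi-C\frac mN\Big).
\]
As $\frac\kappa N\ge\frac15$ and $\frac{1-s}3\le\frac16$, Lemma \ref{L:gain} shows that this is at least $cm|W|^3$. By \eqref{small} we have $m\ge cN|W|$. Hence
\begin{equation}\label{step4}
\frac1N\Dv Y_7\ge cW^4-\frac CN\sN .
\end{equation}

We now fix $K$ so large that $K$ times the positive terms in \eqref{step3} and \eqref{step4} dominate the second and third terms on the right of \eqref{step2}. Adding the inequalities gives
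\[
\frac{\dv\mathscr X}{B\varrho V}\ge\Big(c-\frac C{\sqrt N}-\frac{CK}N\Big)\sN .
\]
For $N\ge N_0$ the right-hand side is at least $\frac c2\sN\ge\frac c2W^4$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Let $N=n+1\ge N_0$. Let $u\not\equiv0$ be a finite energy solution of \eqref{yam}, and let $v$ be the corresponding solution of \eqref{sph}. Suppose that \eqref{contra} holds. Since $A$ and $B$ are bounded, Lemma \ref{L:flux} gives
\[
\lim_{x\to0^+}\int_{\{1-|\zeta|^2>x\}}\dv\mathscr X\,d\mathrm{vol}=0 .
\]
By Proposition \ref{P:pos} this forces $W\equiv0$. On the other hand, $F$ is positive and vanishes at $\bS$, so it has a maximum point in $\bB$. At that point $p=0$, and $W=1-e^{-\vf}>0$. This contradiction shows that \eqref{contra} fails.

By Lemma \ref{L:F} we thus have $v=\sP(\zeta,\cdot)^\alpha$ for some $\zeta\in\bB$. Hence $u$ is a left translate of one of the functions \eqref{bubble}. \qed

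\end{document}
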